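\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\M}{\overline{M}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\PEff}{\overline{\operatorname{Eff}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\DD}[1]{\boldsymbol{D_{#1}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\title{Extreme Divisors on $\M_{0,7}$ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the effective cone of $\M_{0,7}$ over characteristic $p$ equals the effective cone over characteristic 0 if and only if $p\neq 2$. In every characteristic, the extreme divisors form finitely many orbits under an explicit group of pseudo-automorphisms. Over characteristic 2, the prime divisors whose classes are not pseudoeffective over characteristic 0 form a single orbit.
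\end{abstract}

\maketitle

\section{Introduction}

An \emph{extreme divisor} on a projective variety is an effective class, taken up to scaling, that spans an extreme ray of the pseudoeffective cone. The space $\M_{0,n}$ is smooth over $\mathbb{Z}$, and its Picard group does not depend on the base field. One may therefore ask both what its extreme divisors are and how they vary with the characteristic.

The cone $\Eff(\M_{0,6})$ is generated by boundary and Keel--Vermeire divisors \cite{Ve,HaT}. Further divisors on $\M_{0,7}$ were constructed by Castravet and Tevelev \cite{CT}, Opie \cite{Op}, and Doran, Giansiracusa and Jensen \cite{DGJ}. Dutour Sikiri\'c and Jovinelly \cite{DJ} proved that 37 $S_7$-orbits of divisors are extreme over characteristic 0 and over all but finitely many prime characteristics. They also showed that the cone is strictly larger over characteristic 2, and their computer searches led them to suggest that no other prime behaves this way.

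The cone $\PEff(\M_{0,n})$ was shown not to be polyhedral for $n\geq 10$ in \cite{CLTU}, for $n\geq 8$ by Mullane \cite{Mul}, and recently for $n=7$ by Braun \cite{Br}. Braun identifies a triple cover of $\M_{0,7}$ birationally with the Hilbert square of a K3 surface, and obtains an infinite sequence of extreme divisors in every characteristic. Our results concern all extreme divisors, and compare the whole cone across characteristics.

We use the Kapranov basis and the names of divisors from \cite{DJ}. Put
\begin{gather*}
\mathcal{J}=\{012,013,024,035,045,125,134,145,234,235\},\qquad c=2l-\sum_{J\in\mathcal{J}}e_J,\\
\DD{37}=9H-5\sum_{|I|=1}E_I-3\sum_{|I|=2}E_I-\sum_{|I|=3}E_I-\sum_{J\in\mathcal{J}}E_J .
\end{gather*}
Since $c.\DD{37}=-2$, the formula
\begin{equation}\label{sigma}
\sigma(D)=D+(c.D)\DD{37}
\end{equation}
defines an involution of $\Pic(\M_{0,7})$. We will construct a second automorphism $\phi$ from a polarity of the Fano plane. It permutes 49 boundary divisors and sends the other seven to Keel--Vermeire divisors. Let
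\[\Gamma=\langle S_7,\phi,\sigma\rangle,\qquad \Gamma_2=\langle S_7,\phi\rangle .\]

\begin{thm}\label{main}
There is a finite set $\mathcal{D}\subset\Pic(\M_{0,7})$ with the following property. Over every algebraically closed field of characteristic different from $2$, the group $\Gamma$ acts on $\M_{0,7}$ by pseudo-automorphisms, and the cone $\Eff(\M_{0,7})$ is generated by $\Gamma\cdot\mathcal{D}$.

In particular, the effective cone, the pseudoeffective cone and the extreme divisors are the same over all these fields. The extreme divisors are infinite in number and form finitely many $\Gamma$-orbits.
\end{thm}

The same set $\mathcal{D}$ describes the remaining characteristic.

\begin{thm}\label{char2}
Over an algebraically closed field of characteristic $2$, the group $\Gamma_2$ acts on $\M_{0,7}$ by pseudo-automorphisms, and $\Eff(\M_{0,7})$ is generated by $\Gamma_2\cdot(\mathcal{D}\cup\{\DD{37}\})$. The extreme divisors are infinite in number and form finitely many $\Gamma_2$-orbits. The prime divisors whose classes are not pseudoeffective over characteristic $0$ are exactly the $\Gamma_2$-translates of $\DD{37}$.
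\end{thm}

These theorems settle three points left open in \cite{DJ}.

\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}
\item The cone $\PEff(\M_{0,7})$ over characteristic $p$ differs from the one over characteristic $0$ if and only if $p=2$. The same holds for the dual cone of nef curves.
\item All $38$ orbits of divisors listed in \cite{DJ} for characteristic $0$, including that of $\DD{31}=\DD{37}+E_{012}$, are extreme in every characteristic other than $2$.
\item The divisor $Q=\frac12\DD{5}$ is extreme over characteristic $2$.
\end{enumerate}
\end{cor}

We do not enumerate $\mathcal{D}$. Apart from two classes, it consists of generators of one rational polyhedral cone, namely the part of the complex pseudoeffective cone cut out by 219 explicit inequalities. Listing these generators is a finite problem, which we leave open.

The main content of the theorems lies in positive characteristic. Over $\mathbb{C}$, finiteness up to pseudo-automorphisms is what Braun's model and the cone conjecture predict; compare Markman's cone theorem \cite{Mar} and Xu's results on crepant models \cite{Xu}. Spreading out from $\mathbb{C}$ can only treat unspecified large primes. To reach every prime we compare volumes, using the inductive extension argument of Siu and P\u{a}un \cite{Siu,Pa} with boundaries treated in the manner of Hacon and McKernan \cite{HM}. Bhatt's theorem \cite{Bh} replaces Kodaira vanishing, as in the lifting theorems of \cite{BMP}. The lattice computation uses Borcherds' method \cite{Bo}; closely related chambers occur in work of Vinberg \cite{Vi} and Ujikawa \cite{Uj}.

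Section \ref{notation} fixes notation. Section \ref{lattice} studies a quotient of the Picard group of rank 21. Section \ref{complex} constructs $\phi$, $\sigma$ and the polyhedral cone over $\mathbb{C}$, and Section \ref{reduction} reduces $\phi$ and $\sigma$ modulo $p$. Section \ref{lifting} compares volumes. Section \ref{proofs} proves the results above.

\section{Background and Notation}\label{notation}

\subsection{Notation}
Let $k$ be an algebraically closed field. We write $X_k$ for $\M_{0,7}$ over $k$, and $X=X_{\mathbb{C}}$. The markings are $0,\dots,6$. The boundary consists of 21 divisors $\delta_{ij}$ and 35 divisors $\delta_T$, where $T$ always denotes a triple of markings. The Kapranov basis is $H=\psi_6$ and $E_I=\delta_{I\cup\{6\}}$ for $I\subset\{0,\dots,5\}$ with $1\leq|I|\leq3$. The curve classes $l,e_I$ satisfy $l.H=1$ and $e_I.E_I=-1$, and all other pairings are zero. By semicontinuity, a class effective over $\mathbb{C}$ is effective over every $k$.

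The relations among boundary divisors come from the units $\prod(x_i-x_j)^{a_{ij}}$ on $M_{0,7}$, where $\sum_j a_{ij}=0$ for each $i$. Such a unit has order $\ord_I=\sum_{\{i,j\}\subset I}a_{ij}$ along $\delta_I$. These 56 linear forms are nonzero and distinct.

Put $B=\sum\delta_{ij}$. Then $B\sim-3K$, so there is a rational tricanonical form $\theta$ over $\mathbb{Z}$ with divisor $-B$. Since $B$ has simple normal crossings, every exceptional divisor over $(X_k,\frac13B)$ has positive discrepancy. Hence a birational self-map that preserves $\theta$ up to a scalar is a pseudo-automorphism, that is, an isomorphism in codimension one.

\subsection{The lattice $L$}
For $|I|=2,3$, the divisor $\delta_I$ is swept out by curves $R_I$ on which the node moves along the component marked by the complement of $I$. We have $R_I.\delta_I=|I|-5$ and $R_I.\delta_{I\cup\{j\}}=1$ for $j\notin I$. All other boundary intersections vanish. In particular the $\delta_{ij}$ are linearly independent. Let
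\[\pi:\Pic(X_k)\longrightarrow L\cong\mathbb{Z}^{21}\]
be the quotient by the saturation of their span. The classes $r_T=\pi(\delta_T)$ generate $L$. The rule $r_T\cdot\pi(D)=R_T.D$ defines a symmetric form on $L$, with
\[r_T^2=-2,\qquad r_T\cdot r_{T'}=1\ \text{ if }T\cap T'=\emptyset,\qquad r_T\cdot r_{T'}=0\ \text{ otherwise.}\]
For $D=dH-\sum m_IE_I$ this gives
\begin{align*}
\pi(E_{01})\cdot\pi(D)&=2m_{01}-m_{012}-m_{013}-m_{014}-m_{015},\\
\pi(E_{012})\cdot\pi(D)&=d-m_{01}-m_{02}-m_{12}+2m_{012}-m_{345}.
\end{align*}
Every prime divisor $D\neq\delta_T$ has $r_T\cdot\pi(D)\geq0$. Put $h=\frac12\sum r_T$. Then $h\cdot r_T=1$ and $h^2=\frac{35}2$, and $h\cdot\pi(D)\geq0$ for every effective $D$.

\begin{lem}\label{faithful}
An effective divisor $D$ on $X_k$ with $\pi(D)=0$ is supported on $B$. Pseudo-automorphisms of $X_k$ permute the $\delta_{ij}$ and act faithfully on $L$.
\end{lem}
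\begin{proof}
Write $D\sim_{\mathbb{Q}}\sum a_{ij}\delta_{ij}$. If $D\neq0$, then some $a_{ij}$ is positive. Then $R_{ij}.D<0$, so $D$ contains $\delta_{ij}$. Subtracting it and repeating proves the first claim. Thus $|-3K|=\{B\}$, and a pseudo-automorphism $g$ permutes the $\delta_{ij}$.

If $g$ acts trivially on $L$, it fixes each $\delta_T$. For any unit $z$, the divisor of $g^*z/z$ is then supported on $B$, so $g^*z/z$ is constant. Applying this to a cross-ratio $z$ and to $1-z$ gives $g^*z=z$. Hence $g$ is the identity.
\end{proof}

\subsection{Some effective divisors}\label{divisors}
\emph{Keel--Vermeire divisors.} Three disjoint pairs of markings determine the divisor $V$ on which the three corresponding binary quadrics are linearly dependent. For the pairs $01,23,45$, with $x_4=0$ and $x_5=\infty$, its equation is $x_0x_1=x_2x_3$. In every characteristic this equation is irreducible. It vanishes to order one where a \emph{transversal} (one marking from each pair) collides, and to order zero where any other pair or triple collides. So $V$ has integral reduction at every prime, and
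\begin{equation}\label{KV}
\pi(V)=\sum_{T\text{ contains one of the pairs}}r_T-\sum_{T\text{ transversal}}r_T .
\end{equation}

\emph{The class $Q$} \cite{DGJ}. Let $Q=2H-\sum_i E_i-\sum_{i\leq2<j}E_{ij}$. Put $x_6=\infty$, and let $s_i$ and $s_i'$ be the elementary symmetric functions of $x_0,x_1,x_2$ and of $x_3,x_4,x_5$. The quartic
\[(s_2-s_2')^2-4(s_1-s_1')(s_3-s_3')\]
is the discriminant of a difference of two monic cubics, so it is translation invariant. Its multiplicity along $E_I$ is $4$ minus its degree in the variables indexed by $I$. It therefore has class $2Q$ in every characteristic. Outside characteristic 2 it is irreducible, because its restriction $s_2^2-4s_1s_3$ is the Cremona transform of the smooth conic $s_1^2=4s_2$. In characteristic 2 it is the square of an irreducible quadric. So there is always a prime divisor $Q_k$ on $X_k$ of class $2Q$ or $Q$.

\emph{The classes $\DD{31}$ and $\DD{37}$.} We use two facts from \cite{DJ}, where explicit equations are given. The class $\DD{31}=\DD{37}+E_{012}$ is effective over $\mathbb{Q}$, and $\DD{37}$ is the class of a prime divisor over characteristic 2.

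\section{Chambers in the Lattice $L$}\label{lattice}

\subsection{The hyperk\"ahler model}
We use the following result of Braun, which builds on work of Mukai.

\begin{thm}[{\cite[Theorems 3.1 and 4.1, Lemma 5.1]{Br}}]\label{braun}
Let $X'\to X$ be the cyclic triple cover branched along $B$. Let $Y=S^{[2]}$, where $S$ is the K3 surface of Picard rank $20$ and discriminant $3$. There is a birational map $X'\dashrightarrow Y$, equivariant for an action of $\mu_3$ on $S$, which identifies the prime divisors of $Y$ with the prime divisors of $X'$ not lying over $B$.
\end{thm}

\begin{lem}\label{isometry}
Pullback followed by strict transform is an isometry from $L$ onto $\Pic(Y)$ with its Beauville--Bogomolov form $q$. Thus $L$ has signature $(1,20)$ and $L^*/L\cong\mathbb{Z}/6$.
\end{lem}
\begin{proof}
Taking norms of functions shows that $L\to\Pic(Y)$ is injective. Both groups have rank 21, so $\mu_3$ acts trivially on $\Pic(Y)$. By Hilbert's Theorem 90 every class on $Y$ contains an invariant divisor, so the map is onto.

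Let $\omega$ be the symplectic form on $Y$. Since $X'$ has quotient singularities, $\omega$ defines a class in $H^2(X',\mathbb{C})$. The group $\mu_3$ acts on this class by a nontrivial character, because $X$ is rational. So the class vanishes on the ramification divisor.

On a common resolution of $X'$ and $Y$, consider the pairing $\int\alpha\alpha'\omega\bar\omega$. By the projection formula, a divisor exceptional over $Y$ is orthogonal to all pullbacks from $Y$ and to all pullbacks from $X'$. The pullbacks of $D$ and of $\pi(D)$ differ by such divisors. Hence $q(\pi D,\pi D')$ is a fixed multiple of $\int_{X'}DD'\omega\bar\omega$, and it vanishes when $D$ and $D'$ are disjoint.

It follows that $q(r_T,r_{T'})=0$ when $|T\cap T'|$ is 1 or 2. By \eqref{pairs} below, a linear form on $L$ with these zeros is a multiple of $R_T$. Since $q$ is symmetric and the disjointness graph on triples is connected, $q$ is an integer multiple of our form. As $q$ has discriminant 6 and signature $(1,20)$, the multiple is 1.
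\end{proof}

The relations in Section \ref{notation} show that a function $x(T)$ on triples defines a linear form $r_T\mapsto x(T)$ on $L$ if and only if there are numbers $\gamma_i$ with
\begin{equation}\label{pairs}
\sum_{T\supset\{i,j\}}x(T)=\gamma_i+\gamma_j\quad\text{for all }i\neq j.
\end{equation}
We identify $L^*$ with the integer-valued functions of this kind. Put $N=\sum_Tx(T)=2h\cdot x$ and $n_i=\sum_{T\ni i}x(T)$. Summing \eqref{pairs} and using $2\gamma_i\in\mathbb{Z}$ gives
\begin{equation}\label{degrees}
10\gamma_i=4n_i-N,\qquad n_i\equiv-N \pmod 5,\qquad \sum n_i=3N.
\end{equation}

\begin{lem}\label{minimum}
No nonzero $x\in L^*$ satisfies $h\cdot x=0$ and $x^2\geq-2$.
\end{lem}
\begin{proof}
Suppose $h\cdot x=0$. The numbers $b_i=n_i/5$ are integers with sum zero. Write $x=x'+x''$ with $x'(T)=\frac12\sum_{i\in T}b_i$. All the sums \eqref{pairs} vanish for $x''$. The Gram matrix of the $r_T$ multiplies $x'$ by $-5$ and, by inclusion--exclusion, $x''$ by $-3$. In terms of Euclidean norms,
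\[-x^2=\tfrac15|x'|^2+\tfrac13|x''|^2=\tfrac12|b|^2+\tfrac13|x''|^2.\]
This exceeds 2 if $|b|^2>4$. If $|b|^2$ is 2 or 4, then $b$ has two or four entries $\pm1$. In that case $x''(T)\in\frac12+\mathbb{Z}$ for at least 16 triples, and $-x^2\geq\frac73$.

Suppose $b=0$ and $x\neq0$. The triples of the support through a given marking form a weighted graph whose vertex sums vanish. If this graph is nonempty, it has at least four edges and four vertices. So at least five markings lie in at least four triples each. The support then has at least seven elements, and $-x^2\geq\frac73$.
\end{proof}

\subsection{The cone $\Pi$}
We define three elements of $L^*$ as indicator functions of sets of triples.
\[\begin{array}{c|l|c|c|c}
x&\text{support}&x^2&h\cdot x&|S_7x|\\\hline
u&\text{the lines of a Fano plane on }\{0,\dots,6\}&-7/6&7/2&30\\
v&\text{the triples }\{0,\dots,5\}\setminus J\text{ for }J\in\mathcal{J}&-2/3&5&84\\
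w&012,\ 345,\text{ and }ij6\text{ for }i\leq2<j\leq5&-1/2&11/2&70
\end{array}\]
We call the ten triples in the support of $v$ \emph{blocks}. They form the unique $2$-$(6,3,2)$ design. It contains one triple from each complementary pair in $\{0,\dots,5\}$, and its automorphism group $\mathfrak{A}_5$ is 2-transitive. Pairing with each $r_T$ verifies
\begin{gather}
\pi(\DD{37})=3v,\qquad \pi(Q)=2w,\qquad h+3u=\sum_{T\text{ not a line}}r_T,\label{ids}\\
h+\tfrac{15}2v=2\sum_{T\ni6}r_T+\tfrac52\sum_{T\not\ni6,\ T\text{ not a block}}r_T .\label{mid}
\end{gather}
These identities give the norms in the table. Note also that $c.D=v\cdot\pi(D)$.

Call the 219 vectors in the $S_7$-orbits of $r_T,u,v,w$ \emph{wall vectors}, and put
\[\Pi=\{y\in L_{\mathbb{R}}:\ x\cdot y\geq0\text{ for every wall vector }x\}.\]
Let $\mathcal{P}=\{y:y^2\geq0,\ h\cdot y\geq0\}$. A \emph{mirror of the first kind} is a hyperplane $x^\perp$ with $x\in L$ and $x^2=-2$. A \emph{mirror of the second kind} is a hyperplane $x^\perp$ with $x\in L^*$ and $x^2=-\frac23$; such an $x$ has order 3 in $L^*/L$. Reflections in mirrors of either kind preserve $L$.

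\begin{prop}\label{Pi}
\leavevmode
\begin{enumerate}
\item The cone $\Pi$ lies in $\mathcal{P}$, and distinct wall vectors pair nonnegatively.
\item No mirror meets the interior of $\Pi$.
\item Every extreme ray of $\Pi$ is orthogonal to at least $16$ of the $r_T$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A_5$ be the negative definite root lattice with simple roots $\alpha_1,\dots,\alpha_5$ and dual basis $y_1,\dots,y_5$. Put $y_0=0$ and $\rho=\sum y_i$. Then
\[y_i^2=-i(6-i)/6,\qquad \rho\cdot y_i=-i(6-i)/2,\qquad \rho^2=-35/2 .\]
Adjoining $u+y_1$ to $L\oplus A_5$ gives the even unimodular lattice of signature $(1,25)$. We use Conway's description of its reflection chambers \cite[Chapters 23 and 27]{CS}. Each chamber has an isotropic Weyl vector, and its simple roots are the roots that pair to 1 with this vector. The closed chamber contains only countably many isotropic rays.

By Lemma \ref{minimum}, the roots orthogonal to $h$ are those of $A_5$. So exactly one closed chamber $\mathcal{K}$ contains $h$ and has the $\alpha_i$ among its simple roots. The alternating group $\mathfrak{A}_7$ acts trivially on $L^*/L$, so its action extends by the identity on $A_5$ and preserves $\mathcal{K}$. The Weyl vector of $\mathcal{K}$ is therefore $\rho$ plus a multiple of $h$. Being isotropic, it equals $h+\rho$. Thus each $r_T$ is a simple root. By the table, every other wall vector becomes a simple root after adding a suitable $y_i$.

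Conversely, let $x+y$ be a simple root other than the $r_T$, with $x\in L^*$, $y\in A_5^*$ and $x^2<0$. Distinct simple roots pair nonnegatively, so $x(T)\geq0$ and $y\cdot\alpha_j\geq0$. Since $y^2>-2$, we have $y=y_i$ for some $0\leq i\leq5$. Then $N=2+i(6-i)$ is $2,7,10$ or $11$. We apply \eqref{pairs} and \eqref{degrees}.
\begin{itemize}
\item If $N=2$, then all $n_j\geq3$, which is impossible.
\item If $N=7$, then all $n_j=3$, and every pair is covered once. So $x\in S_7u$.
\item If $N=10$, then $n_j=0$ forces $\gamma_j=-1$, which can happen for at most one $j$. So the $n_j$ are $5,5,5,5,5,5,0$. Every pair among six markings is covered twice, and $x\in S_7v$.
\item If $N=11$, then the $n_j$ are $4,4,4,4,4,4,9$. Every pair among the first six markings is covered once. The triples through the last marking form a cubic graph, whose complement consists of the two remaining triples. So $x\in S_7w$.
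\end{itemize}
Simple roots with $x^2\geq0$ impose no condition on $\mathcal{P}$. Hence $\Pi\cap\mathcal{P}=\mathcal{K}\cap L_{\mathbb{R}}$.

The vector $h$ is interior to both $\Pi$ and $\mathcal{P}$. If $\Pi\not\subset\mathcal{P}$, then $\mathcal{K}$ would contain an open piece of $\partial\mathcal{P}$, which is impossible. Distinct wall vectors pair nonnegatively because simple roots do and $y_i\cdot y_j\leq0$. This proves (1).

If $x\in L^*$ and $x^2=-\frac23$, then $x+y_2$ or $x+y_4$ is a root. So every mirror is cut out by a root of the unimodular lattice, which proves (2).

An extreme ray of $\Pi$ is orthogonal to at least 20 wall vectors. The simple roots orthogonal to it form a union of ordinary or extended Dynkin diagrams. In such a diagram the connected subdiagram $A_5$ has at most four neighbors, which proves (3).
\end{proof}

Let $\mathcal{C}\subset\mathcal{P}$ be the closed chamber containing $\Pi$ for the mirrors of the first kind. Let $\mathcal{C}_2\subset\mathcal{C}$ be the one for the mirrors of both kinds.

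\subsection{Two isometries}
Let $\sigma$ be the reflection $y\mapsto y+3(v\cdot y)v$ of $L$.

To define $\phi$, consider the Fano plane of $u$. The triples that are not lines are the complements $T(i,\lambda)$ of $\lambda\cup\{i\}$, where $\lambda$ is a line and $i\notin\lambda$. Two of them are disjoint exactly when their points differ, their lines differ, and neither point lies on either line. This condition is self-dual.

The three lines through $i$ split the other markings into pairs, and so determine a Keel--Vermeire divisor $V_i$. By \eqref{KV}, the function $\pi(V_i)\cdot r_T$ is 2 on the lines through $i$. It is 1 on the other lines and on the four triples $T(i,\lambda)$, and 0 elsewhere. Using \eqref{KV} again gives $\pi(V_i)^2=-2$ and $\pi(V_i)\cdot\pi(V_j)=0$ for $i\neq j$.

Fix a polarity $*$ of the plane. The assignment
\[\phi(r_{T(i,\lambda)})=r_{T(\lambda^*,i^*)},\qquad\phi(r_\lambda)=\pi(V_{\lambda^*})\]
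preserves the Gram matrix, so it defines an isometry of $L$. Pairing with the $r_T$ shows that
\begin{equation}\label{moveh}
\phi(h)=h+6u,\qquad\sigma(h)=h+15v .
\end{equation}
For now, $\Gamma$ and $\Gamma_2$ denote the corresponding groups of isometries of $L$.

\begin{lem}\label{reduce}
The group $\Gamma$ preserves $\mathcal{C}$, and $\Gamma_2$ preserves $\mathcal{C}_2$. A vector $y\in L$ that is nonnegative on the $\Gamma$-orbits of $r_T$ and $w$ lies in $\Gamma\Pi$. A vector $y\in L$ that is nonnegative on the $\Gamma_2$-orbits of $r_T$, $v$ and $w$ lies in $\Gamma_2\Pi$.
\end{lem}
\begin{proof}
By Proposition \ref{Pi}(1), the vector $h+3u$ lies in the relative interior of the facet $\Pi\cap u^\perp$. Comparing norms shows that $u^\perp$ is not a mirror, so $h+3u$ is interior to $\mathcal{C}_2$. By \eqref{ids} it is fixed by $\phi$. Similarly, $\sigma$ fixes $h+\frac{15}2v$, which is interior to $\mathcal{C}$. This proves the first claim.

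For the other claims, note that $h$ takes values in $\frac12\mathbb{Z}_{\geq0}$ on the orbit of $y$. Replace $y$ by a translate that minimizes $h\cdot y$. By \eqref{moveh}, $y$ is then nonnegative on $S_7u$, and also on $S_7v$ if the group is $\Gamma$. So $y\in\Pi$.
\end{proof}

In particular $\Gamma_2\Pi$ is dense in $\mathcal{C}_2$, and the walls of $\mathcal{C}_2$ are given by the $\Gamma_2$-orbits of $r_T$, $v$ and $w$. We call them walls of type $r$, $v$ and $w$.

\begin{lem}\label{R}
The cone $\Pi$ is contained in the closed convex cone $\mathcal{R}$ generated by $\Gamma_2r_T$.
\end{lem}
\begin{proof}
Let $z\in L$ span an extreme ray of $\Pi$. Consider the Coxeter diagram of the walls of $\mathcal{C}_2$ through $z$. Its components are of finite or affine type. Any two vectors of $\Gamma_2v$ have nonintegral product, and so do any two vectors of $\Gamma_2w$. Hence at most one component contains walls of type $v$, and at most one contains walls of type $w$.

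A component with an edge between types $r$ and $v$ is $G_2$ or $\widetilde G_2$. A component with an edge between types $r$ and $w$ is $\widetilde A_1$. By Proposition \ref{Pi}(3), some component $\Phi$ therefore consists entirely of walls of type $r$.

Suppose $z^2=0$, and take $r\in\Phi$. For large $m$, the vector $mz-r$ is a positive root orthogonal to $z$. Its support is connected and not orthogonal to $r$, so it lies in $\Phi$. Thus $z\in\mathcal{R}$. If instead $z^2>0$, let $y_z\in\mathcal{R}$ be the sum of the positive roots of $\Phi$. Then $z-\varepsilon y_z\in\mathcal{C}_2$ for small $\varepsilon>0$.

Now suppose that a linear form $f$ is nonnegative on $\mathcal{R}$ but not on $\Pi$. The infimum of $f(y)/(h\cdot y)$ on $\mathcal{C}_2\setminus\{0\}$ is negative. It equals the infimum over the vectors $gz$, with $g\in\Gamma_2$ and $z$ as above. Only those with $z^2>0$ give negative values. For these, $gz$ stays at a fixed hyperbolic distance from $gh\in\mathcal{R}$, so the two rays approach each other as $g$ leaves every finite set. The infimum is therefore attained at some $gz$. But $g(z-\varepsilon y_z)$ gives a smaller value, a contradiction.
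\end{proof}

\section{Pseudo-automorphisms and a Polyhedral Cone over $\mathbb{C}$}\label{complex}

We use the following facts about the Hilbert square $Y$.
\begin{enumerate}
\item[(a)] Distinct prime divisors pair nonnegatively. The closed movable cone consists of the classes in $\mathcal{P}$ that pair nonnegatively with all prime divisors, and it is a chamber for the reflections in $(-2)$-classes \cite[\S\S5, 6 and Theorem 9.17]{Mar}.
\item[(b)] An integral Hodge isometry of $H^2(Y)$ that preserves this chamber is induced by a birational self-map \cite[Theorem 1.6 and Lemma 9.2]{Mar}. This map is unique \cite[Proposition 10]{Be}.
\item[(c)] A nonzero rational isotropic class in this chamber is pulled back from an ample class on the base of a Lagrangian fibration of some birational hyperk\"ahler model \cite[Corollary 1.1]{Mat}.
\end{enumerate}
By (a), the class $h$ lies in the closed movable cone, so this cone is $\mathcal{C}$. A class $y\in\mathcal{C}$ has volume $3(y\cdot y)^2$ by the Fujiki relation. The birational contraction $X\dashrightarrow Y/\mu_3$ contracts exactly $B$. Hence, for rational $D$,
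\begin{equation}\label{volume}
\vol_X(D+mB)=(\pi D\cdot\pi D)^2\qquad\text{if }\pi D\in\mathcal{C}\text{ and }m\gg0.
\end{equation}

\begin{prop}\label{realize}
The group $\Gamma$ acts on $X$ by pseudo-automorphisms that are defined over $\mathbb{Q}$ and preserve $\theta$ up to sign.
\end{prop}
\begin{proof}
An element $g\in\Gamma$ acts on $L^*/L\cong\mathbb{Z}/6$ by $\pm1$. It therefore extends to a Hodge isometry acting by $\pm1$ on the transcendental lattice. By (b) and Lemma \ref{reduce}, it comes from a birational self-map of $Y$ that commutes with $\mu_3$. This map preserves the volume form, whose cube is a constant multiple of the pullback of $\theta$. So it descends to a pseudo-automorphism of $X$ preserving $\theta$. By Lemma \ref{faithful} we obtain a group action, and each map equals all its Galois conjugates.
\end{proof}

From now on $\Gamma$ also acts on $\Pic(X)$. We verify \eqref{sigma} in Proposition \ref{sigmared}.

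\begin{prop}\label{Sigma}
The cone $\Sigma=\PEff(X)\cap\pi^{-1}(\Pi)$ is generated by finitely many effective classes.
\end{prop}
\begin{proof}
Let $D\in\pi^{-1}(\Pi)$ be rational. The class $\pi D$ is big on $Y$, or zero, or as in (c). So $D+mB\sim_{\mathbb{Q}}G\geq0$ for some $m$, and we may take $G$ big if $(\pi D)^2>0$. For small rational $\varepsilon>0$,
\[\varepsilon D\sim_{\mathbb{Q}}K+\Theta,\qquad\Theta=(\tfrac13-\varepsilon m)B+\varepsilon G,\]
and $(X,\Theta)$ is klt. Choose such boundaries for finitely many generators of $\pi^{-1}(\Pi)$. Together with $\frac13B$ they span a rational polytope of klt boundaries.

Pseudoeffective pairs of dimension four have log minimal models \cite{Sh,Bi}. By the geography of log models, the boundaries in our polytope for which $K+\Theta$ is pseudoeffective form a rational polytope; see \cite[Theorem 3.4]{SC} and \cite[\S2.4]{Xu}. Thus $\Sigma$ is rational polyhedral.

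It remains to show that a rational $D\in\Sigma$ has an effective multiple. If $(\pi D)^2>0$, then $\Theta$ is big, and this is the nonvanishing theorem \cite[Theorem D]{BCHM}.

Otherwise, by (c), the class $\pi D$ is trivial on a covering family of curves on a hyperk\"ahler model $Y'$. Take a smooth birational model $b:Z\to Y'$ that maps to $X$ and to a minimal model of $(X,\Theta)$. Let $P$ be the pullback to $Z$ of the nef log canonical divisor of this minimal model. The negativity lemma gives $P\leq b^*b_*P\leq\varepsilon b^*\pi D$, for a suitable representative of $\pi D$. So $P$ is trivial on a covering family of curves, and the minimal model has nef dimension at most three. A nef klt log canonical divisor of nef dimension at most three is semiample, by \cite[Theorem 4.3]{Am} and log abundance for threefolds.
\end{proof}

\section{Reduction of the Pseudo-automorphisms}\label{reduction}

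In this section and the next, $k$ has characteristic $p>0$, $W$ is its ring of Witt vectors, and $\mathcal{X}$ is $\M_{0,7}$ over $W$.

\begin{lem}\label{special}
Every $g\in\Gamma$ preserves the valuation defined by $X_k\subset\mathcal{X}$ and induces a pseudo-automorphism $\bar g$ of $X_k$. If $p\neq2$, then $\bar\sigma$ is not the identity.
\end{lem}
\begin{proof}
The map $g$ is defined at the generic point $\eta$ of $X_k$. In suitable \'etale coordinates over $W$ near $g(\eta)$, the form $\theta$ is a unit times $(dz_1\wedge\dots\wedge dz_4)^3/(z_1\cdots z_m)$. Let $a$ and $e$ be the orders at $\eta$ of $g^*(z_1\cdots z_m)$ and $g^*(dz_1\wedge\dots\wedge dz_4)$. Since $dp=0$, we have $e\geq a\geq0$. Since $g^*\theta=\pm\theta$, we have $3e=a$. So $e=0$, which means that $g$ is \'etale at $\eta$, and $g(\eta)=\eta$. The induced birational map of $X_k$ preserves $\theta$ up to sign, so it is a pseudo-automorphism.

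Choose a nonzero function $z$ with $\sigma^*z=-z$, and scale it by a power of $p$ to be a unit at $\eta$. If $p\neq2$, its reduction is not fixed by $\bar\sigma$.
\end{proof}

We must still show that $\bar g$ and $g$ act in the same way on the Picard group. Write $D_k$ for the special fiber of the closure of a divisor $D$. For every unit $z$ on $M_{0,7}$, Lemma \ref{special} gives an equality of divisors
\begin{equation}\label{units}
\sum_I\ord_I(z)\,\bar g(\delta_I)=\sum_I\ord_I(z)\,(g\delta_I)_k .
\end{equation}

\begin{prop}\label{phired}
For every $p$, the maps $\bar\phi$ and $\phi$ act in the same way on $\Pic(\M_{0,7})$.
\end{prop}
\begin{proof}
The only prime divisor with image $r_T$ in $L$ is $\delta_T$. Hence $\phi(\delta_T)$ is the only one with image $\phi(r_T)$. So $\phi$ takes each boundary divisor to a boundary divisor or to some $V_i$, and the 56 divisors $(\phi\delta_I)_k$ are prime and distinct. The forms $\ord_I$ are nonzero and distinct, so \eqref{units} gives $\bar\phi(\delta_I)=(\phi\delta_I)_k$ for all $I$.
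\end{proof}

\begin{prop}\label{sigmared}
Formula \eqref{sigma} holds for $\sigma$ over characteristic $0$, and for $\bar\sigma$ when $p\neq2$.
\end{prop}
\begin{proof}
Let $\tau$ denote either map. It is a nontrivial involution.

\textbf{Step 1: $\tau$ fixes 46 boundary divisors.} Put $x_6=\infty$. For $i<j\leq5$, let $ija$ and $ijb$ be the two blocks containing $ij$. Given integers $t_0,\dots,t_5$ with sum zero, consider the unit $z_t=\prod(x_i-x_j)^{t_a+t_b}$. It has order zero along $\delta_T$ when $T$ is a block. Its orders along $\delta_{i6}$, $\delta_{ij}$, $\delta_{ij6}$ and the remaining $\delta_T$ are
\[2t_i,\qquad t_a+t_b,\qquad 2t_i+2t_j+t_a+t_b,\qquad-2\textstyle\sum_{i\in T}t_i .\]
These 46 linear forms in $t$ are nonzero and distinct.

The map $\sigma$ fixes $\delta_T$ whenever $T$ is not a block, because it fixes $r_T$. So the divisor of $\sigma^*z_t/z_t$ is supported on $B$, and is therefore zero. Thus $\sigma$ preserves the divisor of every $z_t$, and by \eqref{units} so does $\bar\sigma$. Hence $\tau$ fixes each of the 46 divisors.

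By \eqref{pairs}, a linear form on $L$ supported on the blocks has the same sum over every pair in $\{0,\dots,5\}$. The five blocks through a marking form an odd cycle, so the form is a multiple of $v$. The 46 divisors therefore span $c^\perp$. By Lemma \ref{faithful},
\[\tau(D)=D+(c.D)P\]
for an integral class $P$ with $c.P=-2$. This class is $\mathfrak{A}_5$-invariant, since $\mathfrak{A}_5$ commutes with $\sigma$. Put $Z=\DD{37}-P$, so that $v\cdot\pi Z=0$.

\textbf{Step 2: $\pi Z=0$.} Let $T$ be a triple that is not a block, and choose a block $T'$ meeting it. The prime divisor $\tau(\delta_{T'})$ has class $\delta_{T'}+P$ and differs from $\delta_T$. Pairing it with $r_T$ gives $r_T\cdot\pi Z\leq0$.

The class $\tau(\DD{31})=E_{012}+Z$ is effective, so $(h+\frac{15}2v)\cdot\pi Z=h\cdot\pi Z\geq-1$. All coefficients in \eqref{mid} are at least 2. Hence $r_T\cdot\pi Z=0$ for every $T$ that is not a block. These $r_T$ and $v$ span $L_{\mathbb{R}}$, so $\pi Z=0$.

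\textbf{Step 3: $Z=0$.} By Step 2, an effective divisor of class $E_{012}+Z$ contains $E_{012}$. So $Z$ is effective. By Lemma \ref{faithful} and invariance,
\[Z=\alpha\sum_iE_i+\beta\sum_{i<j\leq5}\delta_{ij}\]
with integers $\alpha,\beta\geq0$. The prime divisor $\tau(E_{012})$ has class $\DD{31}-Z$ and degree $9-15\beta$, so $\beta=0$. It differs from $E_{014}$, which is swept out by the curves of class $2l-e_0-e_1-e_4+e_{014}-e_{235}$ obtained by moving the marking 6. Pairing with these curves gives $2-3\alpha\geq0$, so $\alpha=0$.
\end{proof}

\section{Lifting Volumes to Characteristic 0}\label{lifting}

This section proves the following statement.

\begin{prop}\label{lift}
If $\pi D\in\mathcal{R}$, then $D$ has the same volume on $X_k$ and on $X$. It is pseudoeffective on $X_k$ if and only if it is pseudoeffective on $X$.
\end{prop}

We write line bundles additively. A statement holds for \emph{sufficiently ample} $A$ if it holds whenever $A-A_1$ is nef, for some fixed $A_1$. Fujita's vanishing theorem makes Serre vanishing available in this sense.

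Let $Z^+$ denote the absolute integral closure of an integral scheme $Z$. We use two vanishing theorems.
\begin{enumerate}
\item[(V1)] If $Z$ is a projective variety over $k$ and $A$ is ample, then $H^i(Z^+,-A)=0$ for $i<\dim Z$ \cite{HH}.
\item[(V2)] If $\mathcal{Z}$ is integral, proper and flat over $W$ of relative dimension $m$, and $G$ is semiample and big, then $H^i(\mathcal{Z}^+,\OO(-G)/p)=0$ for $i<m$ \cite[Theorem 1.2]{Bh}.
\end{enumerate}
We also use the test ideal $\tau(\fa)$ of a nonzero ideal $\fa$ on a smooth variety \cite{HY,HT}. It is monotone in $\fa$, contains $\fa$, and commutes with localization and with multiplication by principal ideals. A monomial ideal in local parameters has trivial test ideal if $(1,\dots,1)$ is interior to its Newton polyhedron. Let $\Tr^e$ be the trace of the $e$-th Frobenius on the canonical sheaf $\omega$. For every nonzero local section $s$ of $\omega$ and every $e_0$, \cite[Lemma 2.1]{HT} gives
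\begin{equation}\label{test}
\tau(\fa)\,\omega\subset\sum_{e\geq e_0}\Tr^e(\fa^{p^e}s).
\end{equation}

The next lemma uses a regularity argument due to Keeler, in the form given by Musta\c{t}\u{a} \cite{Mus}.

\begin{lem}\label{extend}
Let $Z$ be an integral projective variety of dimension $m$ over $k$. Let $Z'$ be its blow-up along a nonzero ideal $\fa$, with $\fa\OO_{Z'}=\OO(-F)$. For a line bundle $A$ on $Z$, put $A'=A-F$ on $Z'$. Let
\[U(A)\subset H^0(Z,\omega_Z(A))=H^m(Z,-A)^\vee\]
be the space of linear forms that factor through $H^m(Z'^+,-A')$. There is a subsheaf $\mathcal{T}\subset\omega_Z$, containing $\tau(\fa)\omega_Z$ on the smooth locus, such that $H^0(\mathcal{T}(A))\subset U(A)$ for all sufficiently ample $A$.
\end{lem}
\begin{proof}
Fix a very ample $A_0$, and fix $A$ with $A'-mA_0$ ample. The kernel of $H^m(Z,-A)\to H^m(Z'^+,-A')$ is finite dimensional, so it dies on one finite cover $Z''\to Z'$. By duality, $U(A)$ is the image of $H^0(\omega_{Z''}(A'))$ under the trace. The trace of dualizing sheaves is generically surjective. So for some ample $C$ on $Z$ there is a section $s''$ of $\omega_{Z''}(C)$ with trace $s\neq0$.

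Let $q=p^e$ and $a\in H^0(Z,\fa^q(qA-C))$. Then $\Tr^e(as'')$ is a section of $\omega_{Z''}(A')$, and its trace is $\Tr^e(as)$. So $U(A)$ contains the image of the global sections under
\[\mathrm{Frob}^e_*\big(\fa^q(qA-C)\big)\longrightarrow\omega_Z(A),\qquad a\mapsto\Tr^e(as).\]
For $e\gg0$ and $1\leq i\leq m$, Serre vanishing gives
\[H^i\big(Z,\fa^q(qA-qiA_0-C)\big)=H^i\big(Z',q(A'-iA_0)-C\big)=0.\]
The source of the map is therefore 0-regular, and hence globally generated.

Let $\mathcal{T}(A)$ be the subsheaf generated by $U(A)$. By \eqref{test}, $\mathcal{T}$ contains $\tau(\fa)\omega_Z$ on the smooth locus. Finally, $U(A)\cdot H^0(A_2)\subset U(A+A_2)$, and the left side equals $H^0(\mathcal{T}(A+A_2))$ for sufficiently ample $A_2$.
\end{proof}

\begin{defn}
An effective divisor on $\mathcal{X}$ is \emph{good} if it is flat over $W$ with integral special fiber. Let $M=aK+\Delta$, where $\Delta$ is a sum of good divisors. For ideals $\fa,\fb$ on $X_k$, write $\fa\xrightarrow{M}\fb$ if the following holds for all sufficiently ample $A$ on $X_k$.

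Let $N$ be any line bundle on $\mathcal{X}$. Let $t\in H^0(X_k,N-A)$ be a nonzero section that vanishes on no component of $\Delta_k$. If $t\cdot H^0(\fa(A))$ lifts to $H^0(\mathcal{X},N)$, then $t\cdot H^0(\fb(A+M))$ lifts to $H^0(\mathcal{X},N+M)$.
\end{defn}

These arrows can be composed. The ampleness required of $A$ does not depend on $N$ or $t$, so an arrow $\OO\to\OO$ can be applied repeatedly with a fixed $A$.

\begin{lem}\label{step}
\leavevmode
\begin{enumerate}
\item For every nonzero ideal $\fa$, we have $\fa\xrightarrow{K}\tau(\fa)$.
\item If $\mathcal{E}$ is good with special fiber $E$, then $\OO\xrightarrow{K+\mathcal{E}}\fb$ for an ideal $\fb$ whose zero set lies in the singular locus of $E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $Z'$ be the blow-up of $X_k$ along $\fa$. We may assume that $\fa(A)$ is globally generated and $A'$ is ample. Lift a basis of $t\cdot H^0(\fa(A))$, and let $\mathcal{Z}\to\mathcal{X}$ be the blow-up of the base ideal of the lifts. The lifts generate a line bundle $G\subset N$ on $\mathcal{Z}$. The base ideal restricts to $t\fa$ on $X_k$. So the strict transform of $X_k$ is $Z'$, and $G|_{Z'}=A'$. In particular $G$ is big.

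Realize $Z'^+$ as a closed subscheme of $\mathcal{Z}^+$, and put $\Lambda=H^4(\mathcal{Z}^+,-G)$. The two composites
\begin{gather*}
H^4(\mathcal{X},-N)\to\Lambda\to H^4(Z'^+,-A'),\\
H^4(\mathcal{X},-N)\to H^4(X_k,-N)\xrightarrow{\ t\ }H^4(X_k,-A)\to H^4(Z'^+,-A')
\end{gather*}
agree. By (V2), $\Lambda$ has no $p$-torsion. So $\Lambda/p^j$ is free over $W/p^j$ for every $j$, and every $W$-linear map $\Lambda\to k$ lifts to a map $\Lambda\to W$.

By Lemma \ref{extend}, a section $f\in H^0(\tau(\fa)(K+A))$ extends to a linear form on $H^4(Z'^+,-A')$. Pull this form back to $\Lambda$, lift it to $W$, and pull it back to $H^4(\mathcal{X},-N)$. By duality we obtain a section of $K+N$ on $\mathcal{X}$ that reduces to $tf$.

(2) Make the same construction with $\fa=\OO$, so that $Z'=X_k$. Since $t$ does not vanish on $E$, the map $\mathcal{Z}\to\mathcal{X}$ is an isomorphism near the generic point of $E$. So the strict transform $\mathcal{E}'$ of $\mathcal{E}$ contains $E$, and $G$ is big on $\mathcal{E}'$. By going-down we can choose the closed subschemes of $\mathcal{Z}^+$ so that $E^+\subset X_k^+\cap\mathcal{E}'^+$.

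Let $\mathcal{I}$ be the ideal of $\mathcal{E}'^+$ in $\mathcal{Z}^+$, and let $I$ be the ideal of $E^+$ in $X_k^+$. Applying (V2) to $\mathcal{Z}$ and $\mathcal{E}'$ gives $H^3(\mathcal{I}(-G)/p)=0$. So $\Lambda=H^4(\mathcal{I}(-G))$ has no $p$-torsion. It receives a map from $H^4(\mathcal{X},-N-\mathcal{E})$ and maps to $H^4(X_k^+,I(-A))$. As in (1), the product $tf$ lifts for every $f\in H^0(X_k,K+E+A)$ that vanishes on the kernel of
\[H^4(X_k,-A-E)\longrightarrow H^4(X_k^+,I(-A)).\]

The map $H^4(X_k,-A)\to H^4(X_k^+,-A)$ is injective by Lemma \ref{extend}, and $H^3(X_k^+,-A)=0$ by (V1). So the kernel above is the image of the kernel of $H^3(E,-A)\to H^3(E^+,-A)$. It therefore suffices that the residue of $f$ lie in $H^0(\mathcal{T}(A))$, where $\mathcal{T}\subset\omega_E$ is given by Lemma \ref{extend} for the unit ideal on $E$. Define $\fb$ by letting $\fb\cdot\omega_{X_k}(E)$ be the preimage of $\mathcal{T}$.
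\end{proof}

\begin{lem}\label{loops}
We have $\OO\xrightarrow{M}\OO$ in each of the following cases:
\begin{enumerate}
\item $M=K$;
\item $M=2K+B'$, where $B'$ is a sum of distinct components of $B$;
\item $M=\nu K+\mathcal{E}$, where $\mathcal{E}$ is good and $\nu$ is large in terms of $\mathcal{E}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first case is Lemma \ref{step}(1).

For the second, apply Lemma \ref{step}(2) to each component of $B'$, which is smooth, and multiply by the equations of the other components. Adding the results gives $\OO\xrightarrow{K+B'}\fa$. Where $B'=\{z_1\cdots z_m=0\}$, the ideal $\fa$ is generated by the monomials $z_1\cdots z_m/z_i$. Its Newton polyhedron contains $\frac{m-1}m(1,\dots,1)$, so $\tau(\fa)=\OO$. Now apply Lemma \ref{step}(1).

For the third, it suffices by Noetherianity to show that $\tau(\fb)\neq\fb$ whenever the zero set of $\fb$ is nonempty of codimension at least two. Localize at a generic point of this set, with maximal ideal $\mathfrak{m}$. Choose $z\notin\fb$ with $z\mathfrak{m}\subset\fb$. The local ring is regular of dimension at least two, so $\tau(\mathfrak{m})$ is the unit ideal. Hence $z\in z\tau(\mathfrak{m})\subset\tau(\fb)$.
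\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
For $g\in\Gamma_2$, the closure of $g(\delta_T)$ is good. Indeed, by Proposition \ref{phired} its special fiber has the class of the rigid prime divisor $\bar g(\delta_T)$.

By continuity of the volume, we may assume that $D$ is a nonnegative rational combination of finitely many such divisors $\mathcal{E}_m$, plus an arbitrary rational combination of the $\delta_{ij}$. Choose $\nu$ that works in Lemma \ref{loops} for every $\mathcal{E}_m$. Since $K+\frac13B\sim_{\mathbb{Q}}0$, after scaling $D$ down we have $D\sim_{\mathbb{Q}}K+\Theta$ with
\[\Theta=\sum a_{ij}\delta_{ij}+\sum b_m\mathcal{E}_m,\qquad a_{ij},b_m\geq0,\qquad2\max a_{ij}+\nu\sum b_m\leq1.\]
Semicontinuity gives $\vol_X(D)\leq\vol_{X_k}(D)$, so we may assume that $D$ is big on $X_k$.

Let $n$ be large and divisible. Lower each coefficient of $n\Theta$ by the multiplicity of the corresponding divisor in the fixed part of $|n(K+\Theta)|$ on $X_k$, stopping at zero. Call the result $\Delta$, and put $M=nK+\Delta$. Then $H^0(X_k,M)\cong H^0(X_k,nD)$, and a general section of $M$ vanishes on no component of $\Delta_k$. The inequality above shows that $M$ is a sum of classes from Lemma \ref{loops}. So $\OO\xrightarrow{M}\OO$.

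Fix a sufficiently ample $A$ on $\mathcal{X}$, so that in particular $H^0(X_k,A)$ lifts. Let $s_1,s_2,\dots\in H^0(X_k,M)$ be general. If $s_1\cdots s_jH^0(X_k,A)$ lifts, then so does $s_1\cdots s_jH^0(X_k,A+M)$, which contains $s_1\cdots s_{j+1}H^0(X_k,A)$. By induction and linearity,
\[h^0(X,jnD+A)\geq h^0(X,jM+A)\geq\dim\operatorname{im}\big(\operatorname{Sym}^jH^0(X_k,nD)\to H^0(X_k,jnD)\big).\]
Divide by $(jn)^4/4!$ and let $j\to\infty$. The left side tends to $\vol_X(D)$. By Fujita approximation \cite[Theorem 3.3]{LM}, the limit of the right side is arbitrarily close to $\vol_{X_k}(D)$ for large $n$. So the two volumes agree.

The class $\sum_I\delta_I$ is big over every field, and its image lies in $\mathcal{R}$. Applying the equality of volumes to $D+\varepsilon\sum_I\delta_I$ gives the last claim.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{char2} and Corollary \ref{cor}}\label{proofs}

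Now $k$ has any characteristic. The next lemma takes the place of a negative curve on $Q_k$ and on $\DD{37}$.

\begin{lem}\label{negative}
Let $x$ be a wall vector, and let $E$ be a prime divisor on $X_k$ with $\pi E\in\mathbb{R}_{>0}\,x$. Then $x\cdot\pi D\geq0$ for every prime divisor $D\neq E$, and $E$ is extreme.
\end{lem}
\begin{proof}
Since $D$ and $E$ have no common component, the sequence
\[0\to H^0(A)\to H^0(A+mD)\oplus H^0(A+mE)\to H^0(A+mD+mE)\]
is exact for every line bundle $A$ and every $m>0$. Hence, for rational $A$ and $\varepsilon>0$,
\[\vol(A+\varepsilon D+\varepsilon E)-\vol(A+\varepsilon D)-\vol(A+\varepsilon E)+\vol(A)\geq0.\]
Choose $y=\pi A$ interior to $\Pi$, take $\varepsilon$ small, and add a large multiple of $B$ to $A$. By Lemma \ref{R} and Proposition \ref{lift}, all four volumes are given by \eqref{volume}. Letting $\varepsilon\to0$ gives
\[y^2\,(\pi D\cdot\pi E)+2(y\cdot\pi D)(y\cdot\pi E)\geq0.\]
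By continuity this holds on all of $\Pi$. Take $y$ to be the orthogonal projection of $h$ to $x^\perp$. It has $y^2>0$, and it lies in $\Pi$ by Proposition \ref{Pi}(1). We obtain $x\cdot\pi D\geq0$.

It follows that every pseudoeffective class has the form $aE+P$, where $a\geq0$, the class $P$ is pseudoeffective, and $x\cdot\pi P\geq0$. Suppose $E=(aE+P)+(a'E+P')$. Pairing with $x$ gives $a+a'\geq1$, so $P=P'=0$. Thus $E$ is extreme.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{char2}]
Let $G=\Gamma_2$ if $k$ has characteristic 2, and $G=\Gamma$ otherwise. By Propositions \ref{realize}, \ref{phired} and \ref{sigmared}, $G$ acts on $X_k$ by pseudo-automorphisms, with the same action on the Picard group as over $\mathbb{C}$.

Let $\mathcal{D}$ consist of $E_{012}$, $2Q$, and the finitely many effective generators of $\Sigma$ from Proposition \ref{Sigma}. These classes are effective over $\mathbb{C}$, and hence over $k$. So are their $G$-translates.

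Conversely, let $D$ be a prime divisor on $X_k$. Suppose it is not a $G$-translate of $E_{012}$ or $Q_k$, nor of $\DD{37}$ if the characteristic is 2. By \eqref{ids} and Lemma \ref{negative}, $\pi D$ is nonnegative on the $G$-orbits of $r_T$ and $w$. In characteristic 2 it is also nonnegative on the orbit of $v$. Lemma \ref{reduce} gives $g\in G$ with $\pi(gD)\in\Pi$. By Lemma \ref{R} and Proposition \ref{lift}, the class $gD$ is pseudoeffective over $\mathbb{C}$, so it lies in $\Sigma$. This proves both descriptions of $\Eff(X_k)$.

An extreme divisor is proportional to one of the generators, so extreme divisors form finitely many $G$-orbits. The only vectors of $L_{\mathbb{R}}$ fixed by $S_7$ are the multiples of $h$, and $\phi(h)\neq h$. So $\Gamma_2$ fixes no vector in the interior of $\mathcal{P}$, and is therefore infinite. The $r_T$ span $L$, so the extreme divisor $E_{012}$ has an infinite orbit.

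Finally, $\sigma(\DD{37})=-\DD{37}$, and $\PEff(X)$ contains no line. So no $\Gamma_2$-translate of $\DD{37}$ is pseudoeffective over characteristic 0. We have shown that the class of every other prime divisor over characteristic 2 is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows from the two theorems and duality. For (2), the 37 orbits shown to be extreme over characteristic 0 in \cite{DJ} remain extreme by (1). The remaining class is $\DD{31}=\sigma(E_{012})$, which is the image of an extreme divisor. Part (3) is Lemma \ref{negative} with $x=w$.
\end{proof}

\begin{rem}
By Theorem \ref{char2}, the second characteristic 2 divisor $\DD{38}$ of \cite{DJ} is a $\Gamma_2$-translate of $\DD{37}$. The corresponding conjugate of $\sigma$ sends $E_{345}$ to $E_{345}+2\DD{38}$. Outside characteristic 2 this is an extreme divisor of degree 24. It accounts for the divisor sought in \cite[\S4]{DJ}, whose degree was shown there to exceed 23.
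\end{rem}

\end{document}
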